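\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathbf m}
\newcommand{\s}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\ooo}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\Uz}{\mathcal U^{(0)}}
\newcommand{\Vo}{\mathcal V^{(1)}}
\newcommand{\sfc}{\mathsf c}
\newcommand{\sfw}{\mathsf w}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{The Eyring--Kramers law for hypoelliptic Witten Laplacians}
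\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the bottom of the spectrum of the semiclassical Witten Laplacian when the gradient is replaced by a family of vector fields satisfying H\"ormander's condition. For a generic Morse function, the small eigenvalues obey an Eyring--Kramers law, to all orders, in which each saddle point carries its own power of $h$. This power is given by the derived flag of the vector fields, and not by the lengths of commutators, which govern subelliptic estimates. We also prove an optimal comparison with the elliptic Witten Laplacian, valid for every smooth potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivations}
Let $M$ be a compact connected manifold with a smooth volume $dx$, and let $\phi:M\to\R$ be an energy. A particle at temperature $h$ which can only be pushed along given vector fields $X_1,\dots,X_n$ is described by the equation
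\begin{equation}\label{eq:sde}
dx_t=\sum_j\big(-2X_j\phi+h\dv X_j\big)X_j\,dt+\sqrt{2h}\sum_jX_j\circ dB^j_t .
\end{equation}
This is the situation under non-holonomic constraints, or when the noise acts through a few elementary moves, such as rotations of neighbouring coordinates. The process is reversible for the Gibbs measure $e^{-2\phi/h}dx$, and it is ergodic if the iterated brackets of the $X_j$ span $TM$ (H\"ormander's condition). Its relaxation rates are $h^{-1}$ times the eigenvalues of
\begin{equation}\label{eq:P}
P_\phi=\sum_{j=1}^n(hX_j+X_j\phi)^*(hX_j+X_j\phi).
\end{equation}

When $\sum_j|X_ju|^2=|\nabla u|^2$ for a Riemannian metric, $P_\phi$ is the Witten Laplacian $\Delta_\phi$. If $\phi$ is a Morse function, $\Delta_\phi$ has one exponentially small eigenvalue for each local minimum \cite{Wi,HS}. Generically, the non-zero ones are given by the Eyring--Kramers law \cite{Kr}
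\begin{equation}\label{eq:EK}
\lambda=\frac{\mu(\s)}{\pi}\,h\,\sqrt{\frac{\det H_\m}{|\det H_\s|}}\;e^{-2(\phi(\s)-\phi(\m))/h}\,(1+o(1)).
\end{equation}
Here $\s$ is the saddle point through which one leaves the minimum $\m$, $H$ is the Hessian of $\phi$, and $-\mu(\s)$ is the negative eigenvalue of $H_\s$. This was proved in \cite{BGK,HKN}. Michel \cite{Mi} then treated all Morse functions, in which case the prefactors are eigenvalues of weighted graphs. Degenerate potentials are studied, still for elliptic operators, in \cite{ABM,AJV,De1,LNV}.

A large part of the later work has aimed at removing ellipticity. The Kramers--Fokker--Planck operator was treated by H\'erau--Hitrik--Sj\"ostrand \cite{HHS}, and a general class of Fokker--Planck operators by Bony--Le Peutrec--Michel \cite{BLM}. Transition times of kinetic processes are computed in \cite{LRS,WZ}. In all these works the linearized process at a critical point is itself hypoelliptic, and the power of $h$ in \eqref{eq:EK} is unchanged. Other powers were obtained by Delande \cite{De2} for some degenerate Kramers--Fokker--Planck operators with Morse potentials. This is the closest earlier result that we know.

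These results rely on a drift to carry the noise into the missing directions. For \eqref{eq:sde} no such drift is available. The linearized process at a critical point $x$ only moves along the span of the $X_j(x)$, so that it is hypoelliptic only if $P_\phi$ is elliptic at $x$, whatever the potential. To our knowledge, neither the prefactors nor the size of the gap above the small eigenvalues were known for H\"ormander's sums of squares. The purpose of this paper is to compute both, for brackets of any length.

\subsection{Heuristics on a simple example}
Suppose that $\dim M=3$, that $n=2$, and that $X_1,X_2$ and $X_3=[X_1,X_2]$ form a frame of volume one. Let $\phi$ be a Morse function with two minima, $\phi(\underline\m)<\phi(\m)$, and one separating saddle point $\s$. At a critical point let $H=(X_iX_j\phi)_{i,j\le3}$. Let $H'$ be the upper left $2\times2$ block of $H_\s$, and let $S=\phi(\s)-\phi(\m)$. The following is a particular case of Theorem \ref{th:main}.

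\begin{theorem}\label{th:simple}
If $H'$ has a negative eigenvalue $-\mu(\s)$, the first non-zero eigenvalue $\lambda_2$ of $P_\phi$ is given by \eqref{eq:EK}. If $H'$ is positive definite, then
$$
\lambda_2=\frac{h^2}{2\pi}\,\frac{\sqrt{\det H_\m\,|\det H_\s|}}{\operatorname{tr}H'\,\det H'}\;e^{-2S/h}\,(1+\ooo(h)).
$$
\end{theorem}

Both cases occur for open sets of potentials. To understand the second one, take $X_1=\partial_x-\frac y2\partial_z$, $X_2=\partial_y+\frac x2\partial_z$ and $\phi=\frac12(ax^2+by^2-cz^2)$ with $a,b,c>0$. The variables $x,y$ are trapped, and fluctuate with amplitude $\sqrt h$. The barrier has to be crossed in the variable $z$, which only moves through the area swept by $(x,y)$. This area diffuses with coefficient $h^2/(2a+2b)$ instead of $h$.

One could expect a commutator of length $k$ to cost a factor $h^{k-1}$. This is not what happens. A slow variable also ends up fluctuating with amplitude $\sqrt h$, so that the area swept by two variables is only $h$ times slower than the slower of the two. Hence $[[X_1,X_2],[X_3,X_4]]$ costs $h^2$, exactly as $[X_1,[X_1,X_2]]$ does. What matters is the depth to which brackets are nested.

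\section{Framework and results}
Let $M$ be a compact connected Riemannian manifold of dimension $d$, without boundary, and let $dx$ be its volume. We assume that $X_1,\dots,X_n$ are smooth real vector fields whose commutators of length at most $q$ span the tangent space at every point. For $\phi\in C^\infty(M;\R)$, the Friedrichs extension of \eqref{eq:P} has compact resolvent \cite{Ho}. We denote its eigenvalues by $0=\lambda_1<\lambda_2\le\dots$, and those of the Riemannian Witten Laplacian $\Delta_\phi$ by $\lambda_k^\circ$. If $v=e^{-\phi/h}u$, then
$$
\langle P_\phi v,v\rangle=h^2\|Xu\|_\phi^2,\qquad\langle\Delta_\phi v,v\rangle=h^2\|\nabla u\|_\phi^2,
$$
where $\|u\|_\phi^2=\int|u|^2e^{-2\phi/h}dx$ and $|Xu|^2=\sum_j|X_ju|^2$. All functions are real, $h$ is small, and $c,C$ denote positive constants independent of $h$.

\subsection{Labelling of minima}\label{ss:label}
Let $\phi$ be a Morse function, let $\Uz$ be the set of its local minima, and $n_0=\sharp\Uz$. We use the labelling of \cite{HKN,HHS,Mi} in the following form. Fix a total order on $\Uz$ along which $\phi$ is non-decreasing, and let $\underline\m$ be the first element. For a connected component $W$ of a set $\{\phi<\sigma\}$, let $\m(W)$ be the first minimum contained in $W$.

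A critical point $\s$ of index one is a \emph{separating saddle point} if the two local components of $\{\phi<\phi(\s)\}$ near $\s$ belong to different global components $W_+(\s)$ and $W_-(\s)$. We denote the set of these points by $\Vo$, and put $\m_\pm(\s)=\m(W_\pm(\s))$.

For $\m\ne\underline\m$, let $\sigma(\m)$ be the largest $\sigma$ such that the component of $\{\phi<\sigma\}$ containing $\m$ contains no earlier minimum, and let $E(\m)$ be this component for $\sigma=\sigma(\m)$. We set $E(\underline\m)=M$ and $\sigma(\underline\m)=+\infty$. For $\sigma\in\phi(\Vo)$, consider the graph $G_\sigma$ whose vertices are the components of $\{\phi<\sigma\}$ and whose edges are the separating saddle points of level $\sigma$. In each connected component of $G_\sigma$, call \emph{root} the vertex containing the earliest minimum. The vertices which are not roots are exactly the sets $E(\m)$ with $\sigma(\m)=\sigma$.

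\subsection{Derived flag and effective diffusion}\label{ss:flag}
Define finite sets of vector fields by
$$
\cZ_1=\{X_1,\dots,X_n\},\qquad\cZ_{k+1}=\cZ_k\cup\{[Z,Z'],\ Z,Z'\in\cZ_k\}.
$$
Let $\cD_k$ be the $C^\infty(M)$-module generated by $\cZ_k$, so that $\cD_{k+1}=\cD_k+[\cD_k,\cD_k]$. Let $D_k(x)\subset T_xM$ be the set of its values at $x$, and $D_0(x)=\{0\}$. This is the \emph{derived flag}, which is classical in the theory of Pfaffian systems \cite{BCG}. We denote by $R$ the smallest integer such that $D_R(x)=T_xM$ for all $x$. If the step $q$ is chosen minimal, then
$$
1+\log_2q\le R\le q.
$$

Let $x_0$ be a critical point of $\phi$, with Hessian $H=H_{x_0}$. We write $D_i=D_i(x_0)$ and $H(y)=H(y,y)$. For $k\ge1$ consider the condition
\begin{equation}\tag{R$_k$}
\begin{gathered}
\dim D_i(x)\text{ is constant near $x_0$ for every }i<k,\\
\text{and $H$ is positive definite on }D_{k-1}.
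\end{gathered}
\end{equation}
It is void for $k=1$. Under (R$_k$), the Lie bracket induces for $i<k$ an antisymmetric bilinear map $\Omega_i:D_i\times D_i\to D_{i+1}/D_i$, whose image spans $D_{i+1}/D_i$. Let $F_k\simeq D_k/D_{k-1}$ be the $H$-orthogonal complement of $D_{k-1}$ in $D_k$.

\begin{defin}\label{def:chain}
A \emph{chain of length $k$} is a family of polynomial maps $\ell_i:D_{k-1}\to D_i^*$, $1\le i\le k$, such that $\ell_k$ is constant, the values of $\ell_i$ vanish on $D_{i-1}$, and
\begin{equation}\label{eq:chain}
\partial_e\ell_i(e')-\partial_{e'}\ell_i(e)=\ell_{i+1}(\Omega_i(e,e')),\qquad e,e'\in D_i,\quad i<k.
\end{equation}
We call $\ell_k\in F_k^*$ the \emph{top} of the chain. For $\xi\in F_k^*$ we set
\begin{equation}\label{eq:Ak}
A_k(\xi)=\min\Big\{\E\sum_j\ell_1(X_j(x_0))^2,\quad\ell\text{ a chain of length $k$ with top }\xi\Big\},
\end{equation}
where $\E$ is the mean for the Gaussian probability on $D_{k-1}$ proportional to $e^{-H(y)}dy$.
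\end{defin}

We show in Lemma \ref{lem:opt} that \eqref{eq:Ak} is a finite dimensional least squares problem, and that $A_k$ is a positive definite quadratic form on $F_k^*$. Thus $A_kH$ is a diagonalizable endomorphism of $F_k$, and its eigenvalues have the signs of $H|_{F_k}$. One has $A_1(\xi)=\sum_j\xi(X_j(x_0))^2$, and $A_2$ is computed in Section \ref{sec:ex}.

\begin{defin}
The \emph{depth} $r(\s)\in\{1,\dots,R\}$ of a critical point $\s$ of index one is the smallest $r$ such that $H_\s$ is not positive definite on $D_r(\s)$. We say that $\s$ is \emph{admissible} if \textup{(R$_r$)} holds for $r=r(\s)$ and if $H_\s$ takes a negative value on $D_r(\s)$. We then denote by $-\mu(\s)$ the unique negative eigenvalue of $A_rH_\s$.
\end{defin}

Since $H_\s$ has index one, it is then non-degenerate on $D_r(\s)$ and positive definite on the orthogonal of this space. For \emph{any} H\"ormander system, the Morse functions whose saddle points are all admissible form an open dense subset of $C^\infty(M)$. Openness is clear from the definition. For density, the $\dim D_k$ are lower semicontinuous, hence locally constant on a dense open set. One moves the saddle points into this set by a diffeomorphism close to the identity, and then perturbs their Hessians.

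\subsection{Main results}
Determinants of Hessians are taken with respect to $dx$. We write $a(h)\sim\sum_ka_kh^k$ for an asymptotic expansion to all orders.

\begin{theorem}\label{th:main}
Let $\phi$ be a Morse function whose separating saddle points are admissible. There exist positive numbers
\begin{align*}
\sfw_\m&=(\det H_\m)^{-1/2}\,e^{-2\phi(\m)/h}\,b_\m(h),&&\m\in\Uz,\\
\sfc_\s&=\frac{\mu(\s)}{\pi}\,h^{r(\s)}\,|\det H_\s|^{-1/2}\,e^{-2\phi(\s)/h}\,b_\s(h),&&\s\in\Vo,
\end{align*}
with $b_\bullet(h)\sim1+\sum_{k\ge1}b_{\bullet,k}h^k$, such that the following holds. Let $0=\zeta_1<\zeta_2\le\dots\le\zeta_{n_0}$ be the eigenvalues of the quadratic form
$$
Q(f)=\sum_{\s\in\Vo}\sfc_\s\,\big(f(\m_+(\s))-f(\m_-(\s))\big)^2,\qquad f\in\R^{\Uz},
$$
with respect to the norm $|f|^2_\sfw=\sum_\m\sfw_\m f(\m)^2$. Then $P_\phi$ has exactly $n_0$ eigenvalues in $[0,ch^R]$ for some $c>0$, and
$$
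\lambda_k=\zeta_k\,(1+\ooo(h^\infty)),\qquad k=1,\dots,n_0.
$$
\end{theorem}

Let us comment on this statement. If the critical values are distinct, it gives \eqref{eq:EK} with $h$ replaced by $h^{r(\s)}$ (Corollary \ref{cor:gen}). No such assumption is made, however. In the elliptic case all depths are equal to one, and we recover the weighted graphs of \cite{Mi}. In general, saddle points of the same height may have conductances $\sfc_\s$ of different orders. Nothing is assumed on the vector fields, beyond H\"ormander's condition, away from the separating saddle points.

The second result has no genericity assumption, either on the vector fields or on $\phi$.

\begin{theorem}\label{th:comp}
For every $\phi\in C^\infty(M;\R)$ one has, in the sense of quadratic forms,
$$
c\,h^{R-1}\,\Delta_\phi(1+\Delta_\phi)^{-1}\le P_\phi\le C\Delta_\phi .
$$
In particular $\frac c2h^{R-1}\min(\lambda_k^\circ,1)\le\lambda_k\le C\lambda_k^\circ$ for all $k\ge1$.
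\end{theorem}

Thus every estimate on the small eigenvalues of $\Delta_\phi$, for a Morse function or not, carries over to $P_\phi$ up to a factor $h^{R-1}$. At non-admissible saddle points these bounds are all that we prove.

The third result shows that the exponent $R-1$ cannot be improved. It replaces the harmonic approximation, and gives the sharp spectral gap when $\phi$ has only one well.

\begin{theorem}\label{th:harm}
Assume that each $\dim D_k(x)$ is constant on $M$, and let $\phi$ be any Morse function. For each critical point at which $H$ is positive definite on $D_{R-1}$, let $\mu_1,\dots,\mu_p$ be the eigenvalues of $A_RH$, and form the numbers
$$
2\sum_{a=1}^p|\mu_a|\,\big(n_a+\one_{\mu_a<0}\big),\qquad(n_1,\dots,n_p)\in\N^p,\quad \N=\{0,1,\dots\}.
$$
Let $\nu_1\le\nu_2\le\dots$ be the list of all these numbers, with multiplicity. Then $h^{-R}\lambda_k\to\nu_k$ as $h\to0$, for every $k$.
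\end{theorem}

\subsection{General strategy of the proof}
The approach of \cite{HKN,Mi} uses the Witten Laplacian on $1$-forms, which has no direct analogue here. We work on functions only, and we need a spectral gap and accurate quasimodes.

The gap comes from Theorem \ref{th:comp}, proved in Section \ref{sec:comp}. As in H\"ormander's paper \cite{Ho}, we estimate translations along a bracket by means of loops. Related comparisons are used for Markov chains in \cite{DSC} and for hypoelliptic random walks in \cite{LeM}. The new point is that loops of size $\sqrt h$ can be chosen so that they never raise the energy by more than $\ooo(h)$. Each level of nesting then costs one power of $h$ in the quadratic form.

In Section \ref{sec:loc} we construct coordinates near a critical point in which the operator separates into Ornstein--Uhlenbeck operators acting at different speeds. These coordinates play the role of the correctors of reiterated homogenization \cite{BLP}. They differ from the privileged coordinates of sub-Riemannian geometry \cite{Mo}, because the Gibbs weight imposes the same scale $\sqrt h$ in all directions.

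In Section \ref{sec:qm} the local solutions are glued into quasimodes. The use of an error function profile at the saddle points follows \cite{BGK,LM,BLM}. Theorems \ref{th:main} and \ref{th:harm} are proved in Section \ref{sec:proof}, and examples are given in Section \ref{sec:ex}.

\section{Comparison with the elliptic Witten Laplacian}\label{sec:comp}
In this section $u\in C^\infty(M)$. All diffeomorphisms are compositions of a bounded number of flows of fixed vector fields for bounded times. Their Jacobians are therefore bounded above and below. If $\Psi$ is such a map and $\phi\circ\Psi\le\phi+Ch$ on a set $G$, a change of variables gives
\begin{equation}\label{eq:cv}
\|\one_G\;g\circ\Psi\|_\phi\le C'\|g\|_\phi\qquad\text{for all }g.
\end{equation}

Let $d_X$ be the control distance of the $X_j$, and $B_X(x,\varrho)$ its balls. We use three classical facts, which hold uniformly in $x$ for small $\varrho$. By \cite{NSW}, one has $c\operatorname{dist}\le d_X\le C\operatorname{dist}^{1/q}$, and the volume of $B_X(x,2\varrho)$ is at most $C$ times that of $B_X(x,\varrho)$. By \cite{Je}, if $B=B_X(x,\varrho)$ and $u_B$ is the mean of $u$ on $B$, then
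\begin{equation}\label{eq:jer}
\int_B|u-u_B|^2dx\le C\varrho^2\int_B|Xu|^2dx .
\end{equation}

\begin{lemma}\label{lem:err}
Suppose that $\operatorname{dist}(\Psi x,x)\le Ch$ and $\operatorname{dist}(\Psi x,\Psi'x)\le h^{q+1}$ for all $x$. Then $\|u\circ\Psi-u\circ\Psi'\|_\phi\le C'h\|Xu\|_\phi$.
\end{lemma}
\begin{proof}
Take a maximal $h$-separated family $(x_i)$ for $d_X$. The balls $B_X(x_i,h)$ cover $M$, and the balls $B_i=B_X(x_i,2h)$ have bounded overlap by the doubling property. Let $G_i=\Psi^{-1}(B_X(x_i,h))$. For $x\in G_i$ and $h$ small, both $\Psi x$ and $\Psi'x$ belong to $B_i$. Hence
$$
\int_{G_i}|u\circ\Psi-u\circ\Psi'|^2dx\le C\int_{B_i}|u-u_{B_i}|^2dx\le Ch^2\int_{B_i}|Xu|^2dx.
$$
The oscillation of $\phi$ on $G_i\cup B_i$ is $\ooo(h)$. We can therefore insert the weight $e^{-2\phi/h}$ and sum over $i$.
\end{proof}

For a smooth vector field $Z$, let
$$
\omega_Z(u)=\sup_{|t|\le h}\|u\circ e^{tZ}-u\|_\phi .
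$$

\begin{lemma}\label{lem:loop}
For any smooth vector fields $Z,Z'$,
$$
\omega_{[Z,Z']}(u)\le Ch^{-1/2}\big(\omega_Z(u)+\omega_{Z'}(u)\big)+Ch\|Xu\|_\phi .
$$
\end{lemma}
\begin{proof}
Let $|t|\le h$ and $\tau=|t|^{1/2}$. We cut $M$ into four sets according to the signs of $Z\phi$ and $Z'\phi$. Changing the signs of $Z$, $Z'$ and $t$ if necessary, it is enough to estimate $u\circ e^{t[Z,Z']}-u$ on
$$
G=\{Z\phi\le0,\ Z'\phi\le0\}.
$$
Take the word given by Lemma \ref{lem:word}, for $N=2q+2$ and the sign of $t$. Substituting $Z,Z'$ for the two generators, we get a map
$$
\Phi=e^{\tau t_LV_L}\circ\dots\circ e^{\tau t_1V_1},\qquad V_i\in\{Z,Z'\}.
$$
For smooth $g$, the Taylor series of $g\circ\Phi$ in $\tau$ is $e^{\tau t_1V_1}\cdots e^{\tau t_LV_L}g$. It agrees with that of $g\circ e^{\pm\tau^2[Z,Z']}$ up to order $N$. Hence $\operatorname{dist}(\Phi x,e^{t[Z,Z']}x)\le C\tau^{N+1}\le h^{q+1}$, and Lemma \ref{lem:err} gives
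$$
\|u\circ e^{t[Z,Z']}-u\circ\Phi\|_\phi\le Ch\|Xu\|_\phi .
$$

Let $\Psi$ be obtained by stopping the sequence of flows defining $\Phi$ at any intermediate time. Let $\alpha,\alpha'$ be the corresponding partial sums of the $t_i$ attached to $Z$ and to $Z'$. They are non-negative by Lemma \ref{lem:word}. Therefore, for $x\in G$,
\begin{equation}\label{eq:down}
\phi(\Psi x)=\phi(x)+\tau\big(\alpha Z\phi+\alpha'Z'\phi\big)(x)+\ooo(\tau^2)\le\phi(x)+Ch.
\end{equation}
Now cut the sequence into $\ooo(h^{-1/2})$ flows of duration at most $h$. Then $u\circ\Phi-u$ is a sum of $\ooo(h^{-1/2})$ terms $(u\circ e^{t'V}-u)\circ\Psi$, with $|t'|\le h$, $V\in\{Z,Z'\}$ and $\Psi$ as above. By \eqref{eq:cv} and \eqref{eq:down}, each term has norm at most $C\omega_V(u)$ on $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:comp}]
The upper bound follows from $|Xu|\le C|\nabla u|$. Integration along the flow and \eqref{eq:cv} give $\omega_{X_j}(u)\le Ch\|Xu\|_\phi$. By Lemma \ref{lem:loop} and induction on $k$,
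\begin{equation}\label{eq:omk}
\omega_Z(u)\le Ch^{(3-k)/2}\|Xu\|_\phi,\qquad Z\in\cZ_k.
\end{equation}
Write $\cZ_R=\{Z_1,\dots,Z_p\}$ and $\Gamma(t,x)=e^{t_pZ_p}\circ\dots\circ e^{t_1Z_1}(x)$. By \eqref{eq:cv} and \eqref{eq:omk}, the function $\delta_t(x)=u(\Gamma(ht,x))-u(x)$ satisfies
$$
\|\delta_t\|_\phi\le Ch^{(3-R)/2}\|Xu\|_\phi,\qquad t\in[-1,1]^p.
$$
Choose $\chi\in C_c^\infty(]-1,1[^p)$ with integral one, and set $\tilde u(x)=\int u(\Gamma(ht,x))\chi(t)dt$. Then $\tilde u-u=\int\delta_t\chi(t)dt$.

Since $\cZ_R$ spans $TM$, the differential $\partial_t\Gamma$ is onto for small $t$. Given a smooth vector field $V$, there is thus a smooth $\R^p$-valued function $a(t,x)$ such that $\partial_x\Gamma\cdot V=\partial_t\Gamma\cdot a$. Integrating by parts in $t$, we get
$$
hV\tilde u(x)=-\int\delta_t(x)\,\dv_t\big(a(ht,x)\chi(t)\big)\,dt .
$$
Using finitely many $V$ which span $TM$, we obtain
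$$
h^2\|\nabla\tilde u\|_\phi^2+\|u-\tilde u\|_\phi^2\le Ch^{3-R}\|Xu\|_\phi^2=Ch^{1-R}\langle P_\phi v,v\rangle,\qquad v=e^{-\phi/h}u .
$$
On the other hand, the spectral theorem gives
\begin{equation}\label{eq:Kf}
\langle\Delta_\phi(1+\Delta_\phi)^{-1}v,v\rangle=\min_{\tilde v}\big(\langle\Delta_\phi\tilde v,\tilde v\rangle+\|v-\tilde v\|^2\big).
\end{equation}
This proves the lower bound for smooth $v$, hence on the form domain. The statement on eigenvalues follows from the min-max principle.
\end{proof}

\section{Local analysis near a critical point}\label{sec:loc}
We fix a critical point $x_0$ and a chart which identifies a neighbourhood of $x_0$ with a neighbourhood of $0$ in $T_{x_0}M$, and is tangent to the identity. We give weight $1$ to $x$ and weight $2$ to $h$. The symbol $\ooo_k$ stands for a smooth function of $(x,h)$ whose Taylor series at $(0,0)$ only contains monomials of weight at least $k$.

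\subsection{Chains and approximate first integrals}
Assume (R$_k$). Functions on $D_{k-1}$ are extended to $T_{x_0}M$ by means of the $H$-orthogonal projection. We say that a chain of length $k$ is \emph{graded} if $\ell_i$ is a sum of homogeneous polynomials of degrees $k-i,k-i-2,\dots$. In that case
$$
\ell_i^h(x)=h^{(k-i)/2}\ell_i(x/\sqrt h)
$$
is a polynomial in $(x,h)$, homogeneous of weight $k-i$, and the $\ell_i^h$ also satisfy \eqref{eq:chain}.

\begin{lemma}\label{lem:real}
Let $\xi\in T_{x_0}^*M$ vanish on $D_{k-1}$.
\begin{enumerate}
\item[i)] There exists a chain of length $k$ with top $\xi|_{D_k}$.
\item[ii)] For every graded chain $\ell$ with this top, there exists a polynomial $u(x,h)=\xi(x)+\ooo_2$ such that, for $1\le i\le k$,
\begin{equation}\label{eq:fit}
Zu=\ell_i^h(Z(x_0))+\ooo_{k-i+1}\qquad\text{for all }Z\in\cD_i .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
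We prove both points by descending induction on $i$. For i), the homogeneous polynomials $\ell_i^h$ are constructed along with $u$; they do not depend on $h$, and are defined on $T_{x_0}M$. For $i=k$, the function $u=\xi$ satisfies \eqref{eq:fit}.

Let $i<k$, and suppose that \eqref{eq:fit} holds at the levels $i+1,\dots,k$. Since the values of $\ell_{i+1}^h$ vanish on $D_i$, we have $Zu=\ooo_{k-i}$ for $Z\in\cD_i$. Near $x_0$, $\cD_i$ is the module of sections of a subbundle. Hence the part of weight $k-i$ of $Zu$ depends only on $Z(x_0)$, and we denote it by $\ell'(Z(x_0))$. Taking the part of weight $k-i-1$ in the identity $ZZ'u-Z'Zu=[Z,Z']u$, we find
\begin{equation}\label{eq:lp}
\partial_e\ell'(e')-\partial_{e'}\ell'(e)=\ell^h_{i+1}(\Omega_i(e,e')),\qquad e,e'\in D_i .
\end{equation}

In case ii), \eqref{eq:chain} and \eqref{eq:lp} show that the $1$-form $\ell_i^h-\ell'$ is closed along $D_i$. By the Poincar\'e lemma with parameters, it is equal to $dw|_{D_i}$ for a polynomial $w$ which is homogeneous of weight $k-i+1$.

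In case i), we observe that $\Omega_i$ vanishes on $D_{i-1}\times D_{i-1}$, because $[\cD_{i-1},\cD_{i-1}]\subset\cD_i$. Hence $\ell'$ is closed along $D_{i-1}$. We choose $w$, homogeneous of degree $k-i+1$, so that $\ell_i^h:=\ell'+dw|_{D_i}$ vanishes on $D_{i-1}$. By \eqref{eq:lp}, this form satisfies \eqref{eq:chain}.

In both cases $u+w$ satisfies \eqref{eq:fit} at level $i$. It still does at the higher levels, since $dw=\ooo_{k-i}$. This completes the induction. In case i) it remains to restrict the $\ell_i^h$ to $D_{k-1}$, which preserves \eqref{eq:chain}.
\end{proof}

\begin{lemma}\label{lem:opt}
For $\xi\in F_k^*$, the minimum \eqref{eq:Ak} is attained at a unique chain $\ell^\xi$. This chain is graded and depends linearly on $\xi$. The quadratic form $A_k$ is positive definite.
\end{lemma}
\begin{proof}
By \eqref{eq:chain}, $\ell_i$ determines $\ell_{i+1}$, because the image of $\Omega_i$ spans $D_{i+1}/D_i$. So the quantity minimized in \eqref{eq:Ak} is a positive definite quadratic form on the vector space of chains.

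Let $\pi_j$ be the orthogonal projection on the Hermite polynomials of degree $j$ for our Gaussian measure. One has $\partial_e\pi_j=\pi_{j-1}\partial_e$. Hence, if $\ell$ is a chain, $(\pi_{k-i}\ell_i)_i$ is a graded chain with the same top, and its norm is not larger. We may therefore minimize over the graded chains with top $\xi$. They form a finite dimensional affine space, which is not empty by Lemma \ref{lem:real}. All the assertions follow.
\end{proof}

\subsection{Normal form}
In the rest of this section we fix $r\ge1$ and assume that (R$_r$) holds, that $H$ is non-degenerate on $D_r$, and that $H$ is positive definite on the orthogonal $F_{r+1}$ of $D_r$. This covers an admissible saddle point with $r=r(\s)$. It also covers the critical points of Theorem \ref{th:harm}, with $r=R$ and $F_{R+1}=\{0\}$.

The decomposition $T_{x_0}M=F_1\oplus\dots\oplus F_{r+1}$ is $H$-orthogonal. We write $y=(y_1,\dots,y_{r+1})$ accordingly, $y_{<k}=(y_1,\dots,y_{k-1})$, and $\nabla_k$ for the gradient in $y_k$. We choose linear coordinates in each block so that $H$ is diagonal with entries $\pm1$, and $A_1,\dots,A_r$ are diagonal. The entries of $A_k$ are then the absolute values of the eigenvalues of $A_kH$. Let $t$ be the group of coordinates for which the sign of $H$ is negative. It is a part of $y_r$, and
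$$
H(y)=|y|^2-2|t|^2 .
$$

For $k\le r$, define $F_k$-valued polynomials $\Lambda_j^k(y_{<k})$ by $\Lambda_j^k\cdot\xi=\ell_1^\xi(X_j(x_0))$. By definition,
\begin{equation}\label{eq:diag}
\E\sum_j(\Lambda_j^k\cdot\xi)^2=A_k(\xi).
\end{equation}
Moreover, for $i<k$ and any polynomial $v(y_i,\dots,y_{k-1})$,
\begin{equation}\label{eq:orth}
\E\sum_j(\Lambda_j^k\cdot\xi)\,(\Lambda_j^i\cdot\nabla_iv)=0 .
\end{equation}
To see this, take the optimal chain of length $i$, replace its top by $\nabla_iv(y)$, and complete it by zero at the levels $i+1,\dots,k$. Equation \eqref{eq:chain} holds below level $i$, because $\nabla_iv$ is constant along $D_{i-1}$. It holds at level $i$, because $dv$ is closed. We have thus a chain of length $k$ with top zero, and \eqref{eq:orth} is the Euler equation of \eqref{eq:Ak} in the direction of this chain.

We now change coordinates. If $\xi$ is a coordinate of the block $k\le r$, we replace it by the function $u$ that Lemma \ref{lem:real} associates with $\ell^\xi$. If $\xi$ is a coordinate of the block $r+1$, we do the same with the zero chain of length $r$. We obtain coordinates $\tilde x=x+\ooo_2$ on a fixed neighbourhood of $x_0$, which depend smoothly on $h$. This change of variables preserves the classes $\ooo_k$. Set
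$$
\eps=\sqrt h,\qquad\tilde x=\eps y,\qquad Y_j=\eps X_j .
$$
By \eqref{eq:fit} with $i=1$, the Taylor series of $Y_j$ in $\eps$ has polynomial coefficients and is of the form
\begin{equation}\label{eq:Y}
Y_j=\sum_{k=1}^r\eps^{k-1}\big(\Lambda_j^k(y_{<k})+\ooo(\eps)\big)\cdot\nabla_k+\ooo(\eps^r)\cdot\nabla_{r+1}.
\end{equation}
Since $\phi=\phi(x_0)+\frac12H(\tilde x)+\ooo_3$, we also have
\begin{equation}\label{eq:rho}
e^{-2\phi/h}dx=h^{d/2}|\det H|^{-1/2}e^{-2\phi(x_0)/h}\,\rho\;e^{-H(y)}dy,
\end{equation}
where $\rho$ has a Taylor series $1+\eps\rho_1(y)+\dots$ with polynomial coefficients. On a small fixed neighbourhood of $x_0$,
\begin{equation}\label{eq:gauss}
e^{-2|t|^2}\,e^{-2(\phi-\phi(x_0))/h}\le Ce^{-|y|^2/2}.
\end{equation}
Finally, denoting by $*$ the formal adjoint for $e^{-H(y)}dy$,
\begin{equation}\label{eq:L}
e^{\phi/h}P_\phi e^{-\phi/h}=h\rho^{-1}\cL,\qquad\cL=\sum_jY_j^*\rho\,Y_j .
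\end{equation}
On the same neighbourhood, Taylor's formula shows that the expansions of the coefficients of $Y_j$ and of $\rho^{-1}\cL$ up to order $\eps^N$ have remainders $\ooo(\eps^{N+1}\langle y\rangle^{C_N})$.

\subsection{Formal solutions}
We now view $Y_j$, $\rho$ and $\cL$ as formal series in $\eps$. Their coefficients preserve the space
$$
\cP=e^{-|t|^2}\R[y],
$$
on which $(v,w)=\int vw\,e^{-H(y)}dy$ is a scalar product. For $k<r$, let $\cP_k$ be the set of $v\in\cP$ which do not depend on $y_{<k}$ and have zero Gaussian mean with respect to $y_k$. Let $\cP_r$ be the set of $v\in\cP$ which do not depend on $y_{<r}$. Then $\cP=\cP_1\oplus\dots\oplus\cP_r$, and the sum is orthogonal.

The operator $\cL_k=\nabla_k^*A_k\nabla_k$ preserves $\cP_k$, and is diagonal in the basis formed by $e^{-|t|^2}$ times the products of Hermite polynomials. Indeed, $\partial^*\partial=-\partial^2+2y\partial$ in a positive direction, while in a negative direction
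$$
\partial^*\partial\,(e^{-t^2}p)=e^{-t^2}(-p''+2tp'+2p).
$$
If $\mu_a$ are the eigenvalues of $A_kH$, those of $\cL_k$ are thus
\begin{equation}\label{eq:OU}
2\sum_a|\mu_a|(n_a+\one_{\mu_a<0}),
\end{equation}
where $(n_a)\ne0$ if $k<r$. Hence $\cL_0:=\cL_1\oplus\dots\oplus\cL_r$ is bijective on $\cP$, except when $x_0$ is a minimum. In that case it is bijective on the orthogonal of the constants.

\begin{lemma}\label{lem:TLT}
Let $T$ be the multiplication by $\eps^{1-k}$ on $\cP_k$. Then $T\cL T$ maps $\cP[[\eps]]$ into itself, and $T\cL T=\cL_0+\ooo(\eps)$.
\end{lemma}
\begin{proof}
If $v\in\cP_k$, then \eqref{eq:Y} gives $Y_jTv=\Lambda_j^k\cdot\nabla_kv+\ooo(\eps)$. As $T$ is symmetric, for $v\in\cP_k$ and $w\in\cP_i$ we get
$$
(T\cL Tv,w)=\sum_j(\rho\,Y_jTv,Y_jTw)=\sum_j(\Lambda_j^k\cdot\nabla_kv,\Lambda_j^i\cdot\nabla_iw)+\ooo(\eps).
$$
By symmetry we may assume $i\le k$. We integrate first in $y_{<k}$, on which $\nabla_kv$ does not depend. The last sum vanishes for $i<k$ by \eqref{eq:orth}. For $i=k$ it is equal to $(\cL_kv,w)$ by \eqref{eq:diag}.
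\end{proof}

It follows, by solving order by order, that $T\cL T$ is bijective on $\cP[[\eps]]$ when $x_0$ is not a minimum. When $x_0$ is a minimum, it is bijective on the series orthogonal to the constants. This space is preserved because $T\cL T$ is symmetric and vanishes on constants.

\begin{proposition}\label{prop:formal}
\textup{a)} Suppose that $x_0=\s$ is an admissible saddle point of depth $r$, and let $\Theta(t)=\pi^{-1/2}\int_{-\infty}^te^{-\tau^2}d\tau$. There is a unique $\kappa\in\Theta+\eps\cP[[\eps]]$ such that $\cL\kappa=0$. For some real numbers $b_{\s,k}$,
\begin{equation}\label{eq:energy}
\sum_j(\rho\,Y_j\kappa,Y_j\kappa)=\pi^{d/2}\,\frac{\mu(\s)}\pi\,\eps^{2r-2}\Big(1+\sum_{k\ge1}b_{\s,k}\eps^{2k}\Big).
\end{equation}

\textup{b)} If $\psi\in\cP_r$ and $\cL_r\psi=\nu\psi$, there is $\psi_\eps\in\psi+\eps\cP[[\eps]]$ such that $\cL\psi_\eps=\eps^{2r-2}\nu\psi$.
\end{proposition}
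\begin{proof}
a) The function $\Theta$ depends only on $y_r$, its gradient has components in $\cP$, and $\cL_r\Theta=0$. The computation of Lemma \ref{lem:TLT} applies with $\eps^{1-r}\Theta$ in place of $Tv$, and gives
$$
g:=\eps^{1-r}T\cL\Theta\in\eps\cP[[\eps]].
$$
Let $v\in\eps\cP[[\eps]]$ solve $T\cL Tv=-g$, and set $\kappa=\Theta+\eps^{r-1}Tv$. Since $\eps^{r-1}T$ contains no negative power of $\eps$, $\kappa$ has the required form, and $\cL\kappa=0$. Uniqueness holds because $\cL$ is injective on $\cP[[\eps]]$.

We have $Y_j\kappa=\eps^{r-1}(\Lambda_j^r\cdot\nabla_r\Theta+\ooo(\eps))$. By \eqref{eq:diag}, the leading coefficient in \eqref{eq:energy} is
$$
\mu(\s)\int\Theta'(t)^2e^{-H(y)}dy=\frac{\mu(\s)}\pi\int e^{-|y|^2}dy .
$$
The substitution $\iota:(y,\eps)\mapsto(-y,-\eps)$ leaves $\rho$ invariant and changes $Y_j$ into $-Y_j$. By uniqueness, $1-\kappa\circ\iota=\kappa$. Hence $Y_j\kappa$ is invariant under $\iota$, and \eqref{eq:energy} contains only even powers of $\eps$.

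b) If $\nu=0$, then $x_0$ is a minimum and $\nabla_r\psi=0$. We only use this case when $F_{r+1}=\{0\}$, where $\psi$ is constant and $\psi_\eps=\psi$ works. In general, and in particular for $\nu\neq0$, the function $\nu\psi$ is orthogonal to the constants at a minimum, and we solve $T\cL Tv=\nu\psi$ with $v=\psi+\ooo(\eps)$. Then $\psi_\eps=\eps^{r-1}Tv$ has the required properties.
\end{proof}

At a minimum we always take $r=R$, so that $F_{r+1}=\{0\}$. The description of the kernel of $\cL_0$ given after \eqref{eq:OU}, and point b), are to be understood in this way.

\section{Construction of adapted quasimodes}\label{sec:qm}
We work under the assumptions of Theorem \ref{th:main}. We choose functions $b_\s(h)\sim1+\sum_kb_{\s,k}h^k$, with the coefficients of \eqref{eq:energy}. This defines $\sfc_\s$. We fix small disjoint balls $U_\m$ around the minima and set
$$
\sfw_\m=(\pi h)^{-d/2}\int_{U_\m}e^{-2\phi/h}dx .
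$$
By the Laplace method, $\sfw_\m$ has the form stated in the theorem. We also fix a large integer $K$, on which the quasimodes will depend.

\subsection{Quasimodes near a saddle point}
Let $\s\in\Vo$. Let $\theta_\s$ be the negative coordinate of $\tilde x$ at $h=0$, so that $t=\theta_\s/\eps+\ooo(\eps)$. The form $H_\s$ is positive definite on the tangent space to $\{\theta_\s=0\}$. We choose the sign of $t$ so that $W_\pm(\s)$ lies on the side $\pm\theta_\s>0$ near $\s$. Let $\kappa_\s$ be the series of Proposition \ref{prop:formal} a), truncated at order $\eps^N$. It is a smooth function on a small ball $U_\s$ around $\s$, whose derivatives are polynomially bounded in $1/h$.

\begin{lemma}\label{lem:kappa}
If $N$ is large enough, then for every fixed neighbourhood $V\subset U_\s$ of $\s$,
\begin{gather}
h^2\int_V|X\kappa_\s|^2e^{-2\phi/h}dx=(\pi h)^{d/2}\,\sfc_\s\,(1+\ooo(h^K)),\label{eq:k1}\\
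\int_V|P_\phi(e^{-\phi/h}\kappa_\s)|^2dx=\ooo(h^{K+d/2})\,\sfc_\s .\label{eq:k2}
\end{gather}
Moreover, on $U_\s\setminus(V\cup\{\theta_\s=0\})$ and for $|\alpha|\le2$,
\begin{equation}\label{eq:k3}
|\partial^\alpha(\kappa_\s-\one_{\theta_\s>0})|^2e^{-2\phi/h}\le e^{-2(\phi(\s)+c)/h}.
\end{equation}
\end{lemma}
\begin{proof}
The function $\kappa_\s-\one_{\theta_\s>0}$ and its derivatives in $y$ are $\ooo(\langle y\rangle^Ce^{-t^2})$ outside $\{\theta_\s=0\}$. With \eqref{eq:gauss} this gives \eqref{eq:k3}, since $|y|^2\ge c/h$ outside $V$. The formal identity $\cL\kappa=0$ and Taylor's formula give $\rho^{-1}\cL\kappa_\s=\ooo(\eps^{N+1}\langle y\rangle^{C_N}e^{-t^2})$. Then \eqref{eq:k2} follows from \eqref{eq:L} and \eqref{eq:gauss}. Finally $h^2|X\kappa_\s|^2=h\sum_j|Y_j\kappa_\s|^2$. By \eqref{eq:rho}, \eqref{eq:gauss} and the Laplace method, the integral in \eqref{eq:k1} has an expansion in powers of $\eps$, whose first terms are those given by \eqref{eq:energy}. Their number tends to infinity with $N$.
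\end{proof}

\subsection{Global quasimodes}
Take the balls $U_\s$ and $U_\m$ pairwise disjoint, and so small that the oscillation of $\phi$ on each of them is much smaller than the gaps between distinct critical values. Let $\chi_\s\in C_c^\infty(U_\s)$ be equal to $1$ near $\s$. Let $\eta>0$ be small.

Fix $\sigma\in\phi(\Vo)$ and put $O=\{\phi<\sigma+2\eta\}$. For $\s\in\Vo$ of level $\sigma$, the set $\Sigma_\s=O\cap U_\s\cap\{\theta_\s=0\}$ is a disc of diameter $\ooo(\sqrt\eta)$, near which $\chi_\s=1$. By Morse theory, $O$ is obtained from a lower sublevel set by attaching one handle for each critical point of level $\sigma$, and $\Sigma_\s$ cuts the handle attached at $\s$. The other handles do not join different components. Hence distinct components of $\{\phi<\sigma\}$ lie in distinct components of $O\setminus\bigcup_\s\Sigma_\s$.

For $\m$ with $\sigma(\m)=\sigma$, let $g_\m$ be the indicator function of the component of $O\setminus\bigcup_\s\Sigma_\s$ containing $E(\m)$. Its jump across $\Sigma_\s$ is
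$$
j_\s(\m)=\one_{E(\m)=W_+(\s)}-\one_{E(\m)=W_-(\s)} .
$$
Let $\chi_\sigma\in C_c^\infty(O)$ be equal to $1$ on $\{\phi\le\sigma+\eta\}$. We define
\begin{equation}\label{eq:psi}
\psi_\m=\chi_\sigma\Big(g_\m+\sum_{\s\in\Vo,\ \phi(\s)=\sigma}j_\s(\m)\,\chi_\s\,(\kappa_\s-\one_{\theta_\s>0})\Big),
\end{equation}
and $\psi_{\underline\m}=1$. The jumps cancel, so that $\psi_\m$ is smooth. On each ball $U_{\m'}$ it is equal to the constant $\one_{E(\m)}(\m')$.

All the minima of $E(\m)$ other than $\m$ come after $\m$. Every $f\in\R^{\Uz}$ can therefore be written in a unique way as $f=\sum_\m a_\m\one_{E(\m)}$, and
\begin{equation}\label{eq:tri}
|a_\m|\le C\max\{|f(\m')|,\ \phi(\m')\le\phi(\m)\}.
\end{equation}
We set
$$
u_f=\sum_\m a_\m\psi_\m,\qquad v_f=(\pi h)^{-d/4}e^{-\phi/h}u_f .
$$

\begin{proposition}\label{prop:qm}
Uniformly in $f\in\R^{\Uz}$,
\begin{gather*}
\|v_f\|^2=(1+\ooo(e^{-c/h}))\,|f|_\sfw^2,\\
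\langle P_\phi v_f,v_f\rangle=(1+\ooo(h^K))\,Q(f),\qquad\|P_\phi v_f\|^2=\ooo(h^K)\,Q(f).
\end{gather*}
\end{proposition}
\begin{proof}
On $U_\m$ we have $u_f=f(\m)$, so that these balls contribute exactly $|f|^2_\sfw$ to $\|v_f\|^2$. Outside the balls, $\phi\ge\phi(\m)+c$ on the support of $\psi_\m$, and $\psi_\m$ is polynomially bounded. By \eqref{eq:tri}, $a_\m^2e^{-2\phi(\m)/h}\le C|f|^2_\sfw$. This proves the first estimate.

For $\s\in\Vo$ of level $\sigma$, let $J_\s=\sum_{\sigma(\m)=\sigma}a_\m j_\s(\m)$. We claim that
\begin{equation}\label{eq:jump}
J_\s=f(\m_+(\s))-f(\m_-(\s)).
\end{equation}
Indeed, a set $E(\m)$ with $\sigma(\m)>\sigma$ contains both points $\m_\pm(\s)$ or none of them. A set $E(\m)$ with $\sigma(\m)=\sigma$ contains $\m_\pm(\s)$ if and only if it is $W_\pm(\s)$. If $\sigma(\m)<\sigma$ and $E(\m)$ contained $\m_\pm(\s)$, it would be included in $W_\pm(\s)$. Then $\m=\m_\pm(\s)$, which contradicts $\sigma(\m_\pm(\s))\ge\sigma$. This proves \eqref{eq:jump}, and so $Q(f)=\sum_\s\sfc_\s J_\s^2$.

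Give the value $a_\m$ to the vertex $E(\m)$ of $G_\sigma$ when $\sigma(\m)=\sigma$, and the value $0$ to the roots. Then $J_\s$ is the difference of these values along the edge $\s$. Following a path from $E(\m)$ to its root, we get
\begin{equation}\label{eq:coer}
a_\m^2\,e^{-2\sigma(\m)/h}\le Ch^{-R}Q(f),\qquad\m\ne\underline\m .
\end{equation}

Let $V_\s$ be a small fixed ball around $\s$ on which $\chi_\s=\chi_{\phi(\s)}=1$. The functions $\psi_\m$ with $\sigma(\m)\ne\phi(\s)$ are constant on $V_\s$. Hence $u_f-J_\s\kappa_\s$ is constant on $V_\s$. By \eqref{eq:k1} and \eqref{eq:k2}, the union of the $V_\s$ contributes $(1+\ooo(h^K))Q(f)$ to $\langle P_\phi v_f,v_f\rangle$, and $\ooo(h^K)Q(f)$ to $\|P_\phi v_f\|^2$.

Outside this union, \eqref{eq:k3} and the fact that $\phi\ge\sigma+\eta$ on the support of $d\chi_\sigma$ give
$$
|\partial^\alpha\psi_\m|^2e^{-2\phi/h}\le e^{-2(\sigma(\m)+c)/h},\qquad1\le|\alpha|\le2 .
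$$
The operator $e^{\phi/h}P_\phi e^{-\phi/h}$ has no term of order zero. By \eqref{eq:coer}, this region therefore contributes $\ooo(e^{-c/h})Q(f)$ to both quantities.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}
\subsection{The exponentially small eigenvalues}
\begin{proof}[Proof of Theorem \ref{th:main}]
For a Morse function, $\lambda_{n_0}^\circ=\ooo(e^{-c/h})$ and $\lambda^\circ_{n_0+1}\ge ch$; see \cite{HS}, or \cite[Section 2]{Mi}. By Theorem \ref{th:comp}, $\lambda_{n_0}$ is exponentially small and $\lambda_{n_0+1}\ge ch^R$. This proves the first assertion.

Let $\Pi$ be the spectral projection on the first $n_0$ eigenvalues of $P_\phi$, and $\Pi'=1-\Pi$. Since $\phi(\m_\pm(\s))<\phi(\s)$, we have $Q(f)\le e^{-c/h}|f|_\sfw^2$. The spectral theorem and Proposition \ref{prop:qm} give
\begin{align*}
\|\Pi'v_f\|^2&\le Ch^{-R}\langle P_\phi v_f,v_f\rangle=\ooo(e^{-c/h})\,|f|^2_\sfw,\\
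\langle P_\phi\Pi'v_f,\Pi'v_f\rangle&\le Ch^{-R}\|P_\phi v_f\|^2=\ooo(h^{K-R})\,Q(f).
\end{align*}
Consequently
$$
\|\Pi v_f\|^2=(1+\ooo(e^{-c/h}))|f|^2_\sfw,\qquad\langle P_\phi\Pi v_f,\Pi v_f\rangle=(1+\ooo(h^{K-R}))Q(f).
$$
In particular $f\mapsto\Pi v_f$ is an isomorphism from $\R^{\Uz}$ onto the range of $\Pi$. By the min-max principle, $\lambda_k=\zeta_k(1+\ooo(h^{K-R}))$ for $k\le n_0$. The numbers $\zeta_k$ do not depend on $K$, which is arbitrary.
\end{proof}

\subsection{The next eigenvalues}
\begin{proof}[Proof of Theorem \ref{th:harm}]
Call \emph{active} a critical point at which $H$ is positive definite on $D_{R-1}$. Section \ref{sec:loc} applies there with $r=R$. Let $\mathcal H=\bigoplus_{x_0}L^2(T_{x_0}M)$, where the sum runs over all critical points. For $v\in L^2(M)$, let $I_hv\in\mathcal H$ be obtained by cutting off $v$ near each $x_0$ and passing to the variable $x/\sqrt h$, with the normalizing factor $h^{d/4}$.

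\emph{Quasimodes.} Let $x_0$ be active, and let $\psi\in\cP_R$ be an eigenfunction of $\cL_R$ with eigenvalue $\nu$. Truncate the series $\psi_\eps$ of Proposition \ref{prop:formal} b) at order $2R$. Multiply it by $h^{-d/4}e^{-(\phi-\phi(x_0))/h}$ and by a cut-off function. By \eqref{eq:gauss} and \eqref{eq:L}, the resulting function $v_\psi$ satisfies
\begin{equation}\label{eq:vpsi}
\|(P_\phi-h^R\nu)v_\psi\|=\ooo(h^{R+1/2}),\qquad I_hv_\psi\longrightarrow e^{-H/2}\psi\quad\text{in }\mathcal H .
\end{equation}
The functions $e^{-H/2}\psi$ can be chosen to form an orthonormal basis of the subspace $\mathcal H_0\subset\mathcal H$ of functions which vanish at the non-active points, and have the form $e^{-|y_{<R}|^2/2}g(y_R)$ at the active ones. By \eqref{eq:OU}, the corresponding eigenvalues are the $\nu_k$. The min-max principle gives $\limsup h^{-R}\lambda_k\le\nu_k$.

\emph{Compactness.} Let $v_h$ be normalized eigenfunctions with eigenvalues $\ooo(h^R)$. By Theorem \ref{th:comp} and \eqref{eq:Kf}, there is $\tilde v_h$ such that $\|v_h-\tilde v_h\|^2+\langle\Delta_\phi\tilde v_h,\tilde v_h\rangle=\ooo(h)$. Hence
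$$
\|h\nabla\tilde v_h\|^2+\big\||\nabla\phi|\tilde v_h\big\|^2=\ooo(h).
$$
Thus $\tilde v_h$ concentrates within $\ooo(\sqrt h)$ of the critical points, and $I_h\tilde v_h$ is bounded in $H^1\cap L^2(|y|^2dy)$. By Rellich's theorem, $I_hv_h$ converges along a subsequence to some $v\in\mathcal H$. Scalar products of two such families pass to the limit.

Let us check that $v\in\mathcal H_0$. For a vector field $Z$, put $\widehat Z=h^{-1/2}(hZ+Z\phi)$. In the variable $y=x/\sqrt h$, its coefficients converge in $C^\infty_{\rm loc}$ to those of $\partial_e+H(e,y)$, where $e=Z(x_0)$. Moreover $[\widehat Z,\widehat{Z'}]=h^{1/2}\widehat{[Z,Z']}$, and $\|\widehat X_jv_h\|=\ooo(h^{(R-1)/2})$. By induction on $k$, the rescaled function $\widehat Zv_h$ is $\ooo(h^{(R-k)/2})$ in $H^{1-k}_{\rm loc}$ for $Z\in\cZ_k$. Taking $k=R-1$, we find that $e^{H/2}v$ is invariant under translations by $D_{R-1}$. If $x_0$ is not active, $D_{R-1}$ contains some $e\ne0$ with $H(e)\le0$. Then $e^{-H}$ is not integrable on any line of direction $e$, and the component of $v$ at $x_0$ vanishes. Hence $v\in\mathcal H_0$.

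\emph{Conclusion.} Fix $k$. From any sequence $h\to0$ we can extract a subsequence along which $h^{-R}\lambda_i\to\bar\nu_i$ for $i\le k$, and the corresponding eigenfunctions converge to an orthonormal family $v_1,\dots,v_k$ of $\mathcal H_0$. Pairing the eigenvalue equation with $v_\psi$ and using \eqref{eq:vpsi}, we get
$$
(\bar\nu_i-\nu)\,\langle v_i,e^{-H/2}\psi\rangle=0 .
$$
So $v_1,\dots,v_k$ belong to the span of the basis vectors with $\nu\le\bar\nu_k$. There are at least $k$ such vectors, that is, $\bar\nu_k\ge\nu_k$.
\end{proof}

\section{Some particular cases and examples}\label{sec:ex}
\subsection{The form of the small eigenvalues}
\begin{corollary}\label{cor:gen}
Under the assumptions of Theorem \ref{th:main}, suppose that $\phi$ is injective on $\Uz\cup\Vo$. For $\m\ne\underline\m$, let $\s=\s(\m)$ be the separating saddle point of level $\sigma(\m)$. Then $\lambda_2,\dots,\lambda_{n_0}$ are, up to their order, the numbers
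$$
\frac{\mu(\s)}\pi\,h^{r(\s)}\sqrt{\frac{\det H_\m}{|\det H_\s|}}\;e^{-2(\phi(\s)-\phi(\m))/h}\,b(h),\qquad\m\ne\underline\m,
$$
where each $b(h)$ has an expansion $1+\sum_{k\ge1}b_kh^k$.
\end{corollary}
\begin{proof}
Each graph $G_\sigma$ has one edge, and \eqref{eq:jump} gives $Q(f)=\sum_{\m\ne\underline\m}\sfc_{\s(\m)}a_\m^2$. The difference $f(\m)-a_\m$ is a sum of coefficients $a_{\m'}$ with $\phi(\m')<\phi(\m)$. Hence $|f|^2_\sfw=(1+\ooo(e^{-c/h}))\sum_\m\sfw_\m a_\m^2$. The non-zero $\zeta_k$ are thus the quotients $\sfc_{\s(\m)}/\sfw_\m$, up to exponentially small relative errors.
\end{proof}

\begin{corollary}
Under the assumptions of Theorem \ref{th:main}, for $2\le k\le n_0$ there exist $\beta_k,S_k>0$ and an integer $r_k\in\{1,\dots,R\}$ such that
$$
\lambda_k=\beta_k\,h^{r_k}e^{-2S_k/h}(1+o(1)).
$$
\end{corollary}
\begin{proof}
Let $e_j$ be the $j$-th elementary symmetric function of the $\zeta_k$. By the Cauchy--Binet formula, it is a combination, with non-negative constant coefficients, of products of $j$ numbers $\sfc_\s$ and $j$ numbers $\sfw_\m^{-1}$. For $j<n_0$, it is therefore equivalent to a \emph{monomial} $\beta h^pe^{-2S/h}$, with $\beta>0$ and $p\in\mathbb Z$.

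As the $\zeta_k$ are non-negative, $e_j$ is comparable to the product of the $j$ largest ones. The $j$-th largest is thus comparable to $\vartheta=e_j/e_{j-1}$. The polynomial $e_j^{-1}\vartheta^{j-n_0}\prod_k(\vartheta z-\zeta_k)$ has bounded coefficients, and one of them is $\pm1$. Each non-zero coefficient is equivalent to a monomial, up to its sign, and so it converges. Hence the ordered roots converge in $[0,+\infty]$, and the $j$-th largest has a finite positive limit. This gives the stated form. Finally $\lambda_k^\circ$ is comparable to $he^{-2S/h}$ for some $S>0$ by \cite{Mi}, and Theorem \ref{th:comp} forces $S_k=S$ and $1\le r_k\le R$.
\end{proof}

\subsection{Saddle points of depth two}
Choose a basis $(e_i)$ of $D_1$ whose dual basis is orthonormal for $A_1$, and in which $H|_{D_1}=\operatorname{diag}(b_i)$, with $b_i>0$. A graded chain of length two with top $\xi$ is given by $\ell_1=\sum_{i,j}C_{ij}y_i\,dy_j$, where $C_{ij}-C_{ji}=\xi(\Omega_1(e_i,e_j))$. Its squared norm is $\sum_{i,j}C_{ij}^2/(2b_i)$. Minimizing over each pair $(C_{ij},C_{ji})$ gives
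$$
A_2(\xi)=\sum_{i<j}\frac{\xi(\Omega_1(e_i,e_j))^2}{2(b_i+b_j)} .
$$
In the second case of Theorem \ref{th:simple}, let $\xi$ vanish on $X_1,X_2$, with $\xi(X_3)=1$. Then $A_2(\xi)=1/(2\operatorname{tr}H')$. The vector $e\in F_2$ with $\xi(e)=1$ satisfies $H_\s(e)=\det H_\s/\det H'$. Therefore
$$
\mu(\s)=\frac{|\det H_\s|}{2\operatorname{tr}H'\det H'} .
$$
In the first case $r(\s)=1$, and $A_1H_\s$ has matrix $H'$. Theorem \ref{th:simple} now follows from Corollary \ref{cor:gen}.

\subsection{Rotations of neighbouring coordinates}
Let $M=SO(n+1)$ with $n\ge2$, and let $X_j$ be the left-invariant vector field generated by $e_j\wedge e_{j+1}$, $1\le j\le n$. The commutators of length at most $k$ span the $e_i\wedge e_j$ with $|i-j|\le k$, so that the step is $q=n$. On the other hand, $D_k$ is spanned by the $e_i\wedge e_j$ with $|i-j|\le2^{k-1}$, so that
$$
R=1+\lceil\log_2n\rceil .
$$
For every smooth potential, restricting the noise to these $n$ rotations therefore costs at most a factor $h^{\lceil\log_2n\rceil}$ in the small eigenvalues, while counting the lengths of commutators would suggest $h^{n-1}$. For every Morse function with a single minimum, the spectral gap of $P_\phi$ is equivalent to $\nu_2h^R$, with $\nu_2>0$ given by Theorem \ref{th:harm}.

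\appendix
\section{Loops in a quadrant}
\begin{lemma}\label{lem:word}
Let $N\ge2$, and let $G$ be the simply connected free nilpotent Lie group of step $N$ with generators $a,b$. For each choice of sign, there exist $t_1,\dots,t_L\in\R$ and $v_1,\dots,v_L\in\{a,b\}$ such that
$$
e^{t_1v_1}\cdots e^{t_Lv_L}=e^{\pm[a,b]}\quad\text{in }G,
$$
and such that all the partial sums $t_1v_1+\dots+t_lv_l$ belong to the quadrant $\R_+a+\R_+b$.
\end{lemma}
\begin{proof}
Let $\gamma=e^ae^b$ and $g_p=\gamma^{-1}e^{\pm[a,b]/p}\gamma$. As $p\to\infty$, $g_p$ tends to the identity. By the local form of Chow's theorem \cite{Mo}, the products of elements $e^{t_ia}$ and $e^{t_ib}$ with $\sum|t_i|\le1$ cover a neighbourhood of the identity. For large $p$, write $g_p$ as such a product. Since $g_p$ belongs to the commutator subgroup, the exponents of this product add up to zero. In the word $e^ae^b\,g_p\,e^{-b}e^{-a}$, the partial sums therefore go from $0$ to $a+b$, stay in $[0,2]a+[0,2]b$, and come back to $0$. This word represents $e^{\pm[a,b]/p}$, and we repeat it $p$ times.
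\end{proof}

\section{List of symbols}
\begin{center}
\begin{tabular}{ll}
$P_\phi$ & \eqref{eq:P}\\
$\Uz,\ \Vo,\ W_\pm(\s),\ \m_\pm(\s),\ \sigma(\m),\ E(\m),\ G_\sigma$ & Section \ref{ss:label}\\
$\cZ_k,\ \cD_k,\ D_k,\ R,\ \Omega_i,\ F_k,\ A_k,\ r(\s),\ \mu(\s)$ & Section \ref{ss:flag}\\
$\sfw_\m,\ \sfc_\s,\ Q$ & Theorem \ref{th:main}\\
$\omega_Z$ & above Lemma \ref{lem:loop}\\
$\ooo_k,\ \Lambda_j^k,\ Y_j,\ \rho,\ \cL,\ \cP_k,\ T$ & Section \ref{sec:loc}\\
$\kappa_\s,\ \psi_\m,\ v_f$ & Section \ref{sec:qm}
\end{tabular}
\end{center}

\end{document}
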